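# Deligne–Lusztig varieties need not be affine

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne and Lusztig proved that their varieties $X(w)$ are affine when $q\ge h$, where $h$ is the Coxeter number. We show that whenever $h\ge 13q$ there is an explicit $w$ for which $X(w)$ is not affine. This answers the affineness question negatively over every finite field, and shows that their bound is optimal up to a constant. It also disproves a recent claim that all $X(w)$ are affine. We further prove that $X(w)$ is affine if and only if its ring of regular functions is finitely generated.

## 1. Introduction

Let $G$ be a connected reductive group over $k=\overline{\mathbb F}_q$, with Frobenius endomorphism $F$ coming from an $\mathbb F_q$-structure. Let $\mathcal B$ be its flag variety and $W$ its Weyl group. For $w\in W$, the Deligne–Lusztig variety is
$$X(w)=\{B\in\mathcal B : (B,FB)\text{ has relative position }w\}.$$
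The question whether $X(w)$ is always affine goes back to [DL].

### Previous results

- $X(w)$ is affine if $q\ge h$ [DL, Theorem 9.7].
- $X(w)$ is always quasi-affine [Ha, Satz 2.3].
- $X(w)$ is affine if $w$ is a Coxeter element [Lu], and more generally if $w$ has minimal length in its $F$-conjugacy class [OR, He, BR]. Further criteria appear in [BR, Hs].
- The vanishing $H^i_c(X(w),\overline{\mathbb Q}_\ell)=0$ for $i<\dim X(w)$, which affineness would imply, holds for all $w$ [DMR, Corollary 3.3.22].

Orlik and Rapoport expected non-affine examples to exist for small $q$, but had none [OR, §1]. In the opposite direction, Brosnan, Hong and Lee [BHL, §3] recently stated that all $X(w)$ are affine, and this has since been quoted as a theorem [GS]. Theorem A contradicts that statement. Section 6 gives two short checks, independent of Theorem A, showing that the argument of [BHL] cannot be correct.

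### New results

Let $I$ index the simple roots $\alpha_i$, and let $\sigma$ be the diagram automorphism induced by $F$. For Theorem A, assume that the root system is irreducible. Split $I=I_0\sqcup I_1$ into two sets of pairwise non-adjacent vertices. For $t\in\mathbb Z$ put
$$I_t=I_{t\bmod 2},\qquad \rho_t=\prod_{i\in I_t}s_i .$$
The automorphism $\sigma$ either preserves or exchanges $I_0$ and $I_1$.

**Theorem A.** *Suppose that $h\ge 13q$. Let $d$ be an integer with $h/2\le d\le h/2+2$, odd if $\sigma(I_1)=I_1$ and even otherwise. Then $X(\rho_1\rho_2\cdots\rho_d)$ is not affine.*

For every $q$, this covers all split and twisted classical groups of large rank, including $\mathrm{GL}_n$ for $n\ge13q$. Over $\mathbb F_2$ it gives an example of dimension $60$ for $E_8$. It also gives one of dimension $163$ for $\mathrm{GL}_{26}$, with
$$w=(1\ 14)(3\ 16)\cdots(13\ 26)\cdot(2\ 12)(4\ 10)(6\ 8)(15\ 25)(17\ 23)(19\ 21).$$
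We have not optimized the constant $13$.

**Theorem B.** *Let $G$, $q$ and $w$ be arbitrary.*

1. *If $y$ is a closed point of a normal surface $Y$, then every morphism $Y\setminus\{y\}\to X(w)$ extends to $Y$.*
2. *$X(w)$ is affine if and only if the $k$-algebra $\mathcal O(X(w))$ is finitely generated.*

*In particular, the varieties of Theorem A have rings of regular functions that are not finitely generated.*

**Corollary C.** *Fix $q$. For the split group $\mathrm{GL}_n$, the proportion of $w\in S_n$ with $X(w)$ not affine has positive lower limit as $n\to\infty$.*

### Method

Our use of boundary strata resembles that of Grosse-Klönne [GK, §§1, 3]. He prescribes pole orders along a normal crossings divisor, and filters the resulting sheaves by line bundles on boundary strata. On the compactified Coxeter variety of $\mathrm{GL}_n$, he computes these line bundles from normal bundles and obtains vanishing from one factor of a product stratum.

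We apply a similar dévissage to the sheaf spanned by the poles of a single regular function, for a much longer word $w$. Each ruled two-dimensional stratum gives a convexity inequality for weighted pole orders. A closed chain of these inequalities produces a boundary valuation at which no regular function has a pole.

Convexity across boundary curves is in the spirit of [GHK]. The use of a bipartite word and a Perron–Frobenius vector goes back to Steinberg [St].

## 2. Weighted pole orders

Let $Z$ be a smooth projective $k$-scheme of pure dimension $N$, with effective divisors $D_1,\dots,D_N$. Put $X=Z\setminus\bigcup D_j$ and $D_J=\bigcap_{j\in J}D_j$, with $D_\emptyset=Z$. Assume:

- **(H1)** Each scheme $D_J$ is smooth of pure codimension $|J|$.
- **(H2)** Every connected component of every $D_J$ meets the finite set $O=D_1\cap\dots\cap D_N$.

Let $\delta_1,\dots,\delta_N$ be the standard basis of $\mathbb R^N$, and order $\mathbb R^N$ coordinatewise. For $m\in\mathbb Z^N$, view $\mathcal O(m)=\mathcal O_Z(\sum m_jD_j)$ as a sheaf of rational functions.

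Near any point, local equations of the $D_j$ through that point define a smooth map to affine space. By flatness, sums and intersections of the sheaves $\mathcal O(m)$ are therefore computed as for monomial modules.

Let $0\ne f\in\mathcal O(X)$. At each $o\in O$, fix local equations $x_j$ of the $D_j$ and expand
$$f=\sum_m f_{o,m}\,x^{-m}\in k[[x_1,\dots,x_N]][(x_1\cdots x_N)^{-1}].$$
The set of $m$ with $f_{o,m}\neq0$ for some $o$ is nonempty and bounded above. By Dickson's lemma, its set $M$ of maximal elements is finite, and each of its elements lies below an element of $M$. Define
$$\phi(c)=\phi_f(c)=\max_{m\in M}\langle c,m\rangle\qquad(c\in\mathbb R^N_{\ge0}).$$
This function is continuous, convex, piecewise linear and positively homogeneous.

**Lemma 1.** *The function $f$ is a global section of $\mathcal N=\sum_{m\in M}\mathcal O(m)$.*

*Proof.* Choose $n$ so large that $\mathcal N\subset\mathcal O(n)$ and $f\in H^0(Z,\mathcal O(n))$. A quotient of a polynomial ring by a monomial ideal has a finite filtration whose factors are quotients by sets of variables. Hence $\mathcal O(n)/\mathcal N$ is locally a successive extension of sheaves $\mathcal O_{D_J}$. Its associated points are thus generic points of components of the $D_J$.

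The support of the image of $f$ in $\mathcal O(n)/\mathcal N$ is therefore a union of such components. This support avoids $O$, by the definition of $M$ and faithful flatness of completion. By (H2) it is empty. ∎

**Definition.** A vector $\gamma\in\mathbb Z^N$ is a *ruling with ends $l,r$*, where $l\ne r$, if the following hold.

- We have $\gamma_l,\gamma_r>0$, and $\gamma_j\le0$ for all other $j$.
- The surface $\Sigma_{l,r}=\bigcap_{j\ne l,r}D_j$ is covered by images of morphisms $u:\mathbb P^1\to\Sigma_{l,r}$ satisfying $\deg u^*\mathcal O(D_j)=\gamma_j$ for every $j$.

The two ends play symmetric roles.

**Lemma 2.** *Let $\gamma$ be a ruling with ends $l,r$. Let $c,c',c''\in\mathbb R^N_{\ge0}$ and $\varepsilon\ge0$ satisfy*
$$c'+c''=c+\varepsilon\gamma,\qquad c_l=c_r=c'_r=c''_l=0.$$
*Then $\phi(c)\le\phi(c')+\phi(c'')$.*

*Proof.* Let $J$ be the complement of $\{l,r\}$. We may add the same small positive multiple of $\sum_{j\in J}\delta_j$ to $c$ and $c'$. By continuity, we may therefore assume $c_j>0$ for all $j\in J$.

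Choose $m^0\in M$ with $\langle c,m^0\rangle=\phi(c)$. Let $M_0$ be the set of elements of $M$ that agree with $m^0$ on $J$, and let $n$ be the coordinatewise maximum of $M_0$. Then $\langle c,n\rangle=\phi(c)$. Some element of $M_0$ agrees with $n$ away from $r$, and some element agrees with $n$ away from $l$. Hence
$$\phi(c')+\phi(c'')\ge\langle c'+c'',n\rangle=\phi(c)+\varepsilon\langle\gamma,n\rangle .$$
It remains to prove $\langle\gamma,n\rangle\ge0$.

Put $\mathcal N'=\sum_{m\in M\setminus M_0}\mathcal O(m)$. Every $m\in M\setminus M_0$ has $m_j<n_j$ for some $j\in J$, since otherwise $\langle c,m\rangle>\phi(c)$. Therefore
$$\mathcal O(n)\cap\mathcal N'\subset\sum_{j\in J}\mathcal O(n-\delta_j).$$
This gives a morphism of sheaves
$$\mathcal N\longrightarrow\frac{\mathcal O(n)+\mathcal N'}{\mathcal N'}\cong\frac{\mathcal O(n)}{\mathcal O(n)\cap\mathcal N'}\longrightarrow\mathcal O(n)|_{\Sigma_{l,r}} .$$
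By Lemma 1, it sends $f$ to a global section of $\mathcal O(n)|_{\Sigma_{l,r}}$. The expansion of this section at $o\in O$ consists of the terms $f_{o,m}x^{-m}$ with $m|_J=m^0|_J$. The section is therefore nonzero.

It remains nonzero on one of the covering curves. So the degree $\langle\gamma,n\rangle$ of $\mathcal O(n)$ on that curve is nonnegative. ∎

Call a collection of rulings *independent* if each of them vanishes at the ends of all the others. Write $z_+=\max(z,0)$.

**Lemma 3.** *Let $\gamma^1,\dots,\gamma^p$ be independent rulings with ends $l_i,r_i$. Let $c,c',c''\ge0$ and $\varepsilon_i>0$ satisfy*
$$c'+c''=c+\sum_i\varepsilon_i\gamma^i,\qquad c_{l_i}=c_{r_i}=c'_{r_i}=c''_{l_i}=0\quad\text{for all }i.$$
*Then $\phi(c)\le\phi(c')+\phi(c'')$.*

*Proof.* If $j$ is not an end and $c_j=0$, the signs force $c'_j=c''_j=\gamma^i_j=0$ for all $i$.

Write $\varepsilon_i\gamma^i=A_i+B_i$, where $A_i=\varepsilon_i\gamma^i_{l_i}\delta_{l_i}$. Then the vector $\xi=c/2-c'+\sum A_i$ is supported on the support of $c$. For $\tau\in\mathbb R^p$ define the path
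$$Q_\tau(z)=\frac c2+z\xi+\sum_i\bigl((\tau_i-z)_+A_i+(z-\tau_i)_+B_i\bigr).$$
There is $z_0\in(0,1)$ such that $Q_\tau(z)\ge0$ whenever $|z|\le z_0$ and all $|\tau_i|<z_0$.

Suppose in addition that the $\tau_i$ are distinct. For small $z>0$ we have
$$Q_\tau(\tau_i-z)+Q_\tau(\tau_i+z)=2Q_\tau(\tau_i)+z\varepsilon_i\gamma^i .$$
By independence, the vanishing conditions of Lemma 2 hold. So the piecewise linear function $\phi\circ Q_\tau$ is convex at each $\tau_i$. It is convex elsewhere because $\phi$ is convex.

Letting $\tau\to0$ shows that $\phi\circ Q_0$ is convex on $[-z_0,z_0]$. The path $Q_0$ is affine on $[-1,0]$ and on $[0,1]$, and
$$Q_0(-1)=c',\qquad Q_0(0)=c/2,\qquad Q_0(1)=c''.$$
Thus $\phi\circ Q_0$ is convex on $[-1,1]$, which gives the inequality. ∎

**Lemma 4.** *Suppose that some nonzero $c\ge0$ satisfies $\phi_f(c)\le0$ for all nonzero $f\in\mathcal O(X)$. Then $X$ is not affine.*

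*Proof.* Fix $o\in O$. The formula $v(\sum a_nx^n)=\min\{\langle c,n\rangle:a_n\ne0\}$ defines a valuation on $\widehat{\mathcal O}_{Z,o}$. It induces a valuation on the function field of the component of $Z$ through $o$. The centre of $v$ on $Z$ lies in $D_j$ whenever $c_j>0$.

For every nonzero $f\in\mathcal O(X)$ we have $v(f)\ge-\phi_f(c)\ge0$. If $X$ were affine, $v$ would therefore also have a centre in $X$. This is impossible because $Z$ is separated. ∎

## 3. Rulings in the compactification

### 3.1. Arbitrary words

For $i\in I$, let $\mathcal B\to\mathcal P_i$ be the $\mathbb P^1$-bundle attached to the minimal parabolic subgroup $P_i$. Call its fibres *$i$-lines*, and let $T_i$ be its relative tangent bundle. The degree of $T_{i'}$ on an $i$-line is $\langle\alpha_{i'},\alpha_i^\vee\rangle$. The map $F$ sends an $i$-line onto a $\sigma(i)$-line, with degree $q$.

Given a reduced word $w=s_{i_1}\cdots s_{i_N}$, put
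$$Z=\{(B_0,\dots,B_N): B_{j-1},B_j\text{ lie on a common }i_j\text{-line},\ B_N=FB_0\},$$
and let $D_j=\{B_{j-1}=B_j\}$. This is the normal crossings compactification of $X(w)$ from [DL, 9.10–9.11]. Each $D_J$ is the analogous variety for a subword. Condition (H1) is the usual transversality coming from $dF=0$; see also [DMR, §2.3].

To check (H2), take the $P_i$ to contain a fixed $F$-stable Borel subgroup. By Lang's theorem,
$$\Bigl\{(x,(y_j)_{j\notin J})\in G\times\prod_{j\notin J}P_{i_j}:\ x^{-1}F(x)=\prod_{j\notin J}y_j\Bigr\}$$
is a $G^F$-torsor over a connected variety. It surjects equivariantly onto $D_J$. Hence $G^F$ permutes the components of $D_J$ transitively. Since $O=\mathcal B^F$ is nonempty and $G^F$-stable, (H2) follows.

**Lemma 5.** *Let $l<r$. In each of the following cases, $\Sigma_{l,r}$ is covered by projective lines on which the degrees of the $\mathcal O(D_j)$ form the stated vector.*

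(a) *If $i_r=i_l$, the vector is*
$$\delta_l+\delta_r+\sum_{l<j<r}\langle\alpha_{i_j},\alpha_{i_l}^\vee\rangle\,\delta_j .$$

(b) *If $i_r=\sigma(i_l)$, the vector is*
$$\delta_l+q\,\delta_r+\sum_{j<l}\langle\alpha_{i_j},\alpha_{i_l}^\vee\rangle\,\delta_j+q\sum_{j>r}\langle\alpha_{i_j},\alpha_{i_r}^\vee\rangle\,\delta_j .$$

*Proof.* A point of $\Sigma_{l,r}$ has the form
$$B_0=\dots=B_{l-1}=B,\qquad B_l=\dots=B_{r-1}=B',\qquad B_r=\dots=B_N=FB .$$
In case (a), fix $B$ and move $B'$ along its $i_l$-line. That line contains both $B$ and $FB$, so we stay in $\Sigma_{l,r}$. The divisors $D_l$ and $D_r$ each have degree $1$ on this curve.

In case (b), fix $B'$ and move $B$ along its $i_l$-line. The image of that line under $F$ is the $i_r$-line through the original $FB$, which contains $B'$. So again we stay in $\Sigma_{l,r}$. Now $D_l$ has degree $1$ and $D_r$ has degree $q$.

For $j\ne l,r$, the curve lies in $D_j$. The divisor $D_j$ is the pullback of the diagonal of $\mathcal B\times_{\mathcal P_{i_j}}\mathcal B$. Hence $\mathcal O(D_j)|_{D_j}$ is the pullback of $T_{i_j}$ under $B_j$. This gives the remaining degrees. ∎

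### 3.2. The bipartite word

Now take $G$ and $d$ as in Theorem A. Then $13\le d<h$, $\sigma(I_1)=I_d$ and $\sigma(I_2)=I_{d-1}$. Put
$$\theta=\pi/h,\qquad g=2\cos\theta .$$
We use two classical facts ([St]; [Bo, Ch. V, §6 and its exercises]).

First, the word $\rho_1\cdots\rho_h$ is a reduced word for the longest element. So $w=\rho_1\cdots\rho_d$ is reduced.

Second, if $C$ is the Cartan matrix, the Perron–Frobenius eigenvalue of $2-C$ is $g$. So there are real numbers $p_i>0$ with
$$\sum_{i\ne i'}p_i\langle\alpha_{i'},\alpha_i^\vee\rangle=-g\,p_{i'}\qquad(i'\in I).\tag{1}$$
By uniqueness of the positive eigenvector, $p_{\sigma(i)}=p_i$.

Label the positions in the word $w$ by pairs $(t,i)$, with $1\le t\le d$ and $i\in I_t$. Call $t$ the *layer* of the position, and put
$$e_t=\sum_{i\in I_t}p_i\,\delta_{(t,i)}\in\mathbb R^N_{\ge0}.$$
Distinct roots in the same layer are orthogonal. Each row of the following table is therefore an independent collection of rulings, by Lemma 5. The last column is the sum of these rulings with weights $p_i$, computed using (1).

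| Case of Lemma 5 | Ends | Weighted sum |
|---|---|---|
| (a), for fixed $2\le t\le d-1$ | $(t-1,i)$ and $(t+1,i)$, for $i\in I_{t-1}$ | $\gamma_t=e_{t-1}-g\,e_t+e_{t+1}$ |
| (b) | $(1,i)$ and $(d,\sigma i)$, for $i\in I_1$ | $\beta=e_1+q\,e_d$ |
| (b) | $(2,i)$ and $(d-1,\sigma i)$, for $i\in I_2$ | $\eta=e_2+q\,e_{d-1}-g\,(e_1+q\,e_d)$ |

For $3\le t\le d-2$, the rulings making up $\gamma_t$ and those making up $\beta$ have disjoint supports. Together they then form an independent collection.

## 4. Proof of Theorem A

### Step 1. The weight

Write $[m]=\sin(m\theta)/\sin\theta$. Both $d$ and $d-2$ lie within $2$ of $h/2$, and $\theta\le\pi/26$. Therefore
$$\min([d],[d-2])\ge\frac{\cos2\theta}{\sin\theta}\ge0.97\cdot\frac{13q}{\pi}>4q.\tag{2}$$
Consider the equation
$$[d]\,(\lambda-q)=\lambda^2-q/\lambda.\tag{3}$$
At $\lambda=q$ the left side is smaller than the right. At $\lambda=2q$ it is larger, by (2). Fix a solution $\lambda\in(q,2q)$ and put
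$$c^*=e_1+\lambda e_d .$$
Let $0\ne f\in\mathcal O(X(w))$ and $\phi=\phi_f$. By Lemma 4, it suffices to show that $\phi(c^*)\le0$.

### Step 2. A path from $c^*$ to $c^*/\lambda$

For $1\le t\le d$ let $v_t=(\cos t\theta,\sin t\theta)\in\mathbb R^2$. Then $v_{t-1}+v_{t+1}=g\,v_t$. These vectors subdivide the convex cone $K$ spanned by $v_1$ and $v_d$. Put
$$a=\frac{[d-2]}{[d-1]},\qquad b=\frac1{[d-1]} .$$
The addition formulas for the sine give
$$v_2=a\,v_1+b\,v_d,\qquad v_{d-1}=b\,v_1+a\,v_d,\qquad g-a=b\,[d].\tag{4}$$

Let $E:K\to\mathbb R^N_{\ge0}$ be the map with $E(v_t)=e_t$ that is linear on each sector spanned by $v_t$ and $v_{t+1}$. Let $\kappa$ be the linear form on $\mathbb R^2$ with
$$\kappa(v_1)=-\lambda/q,\qquad\kappa(v_d)=1/\lambda .$$
By (2) we have $q/[d-2]<\lambda^2<q\,[d-2]$. Hence
$$\kappa(v_2)=\frac b\lambda-\frac{a\lambda}q<0,\qquad \kappa(v_{d-1})=\frac a\lambda-\frac{b\lambda}q>0.\tag{5}$$
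So $\kappa$ vanishes on a ray strictly between $v_2$ and $v_{d-1}$.

Define $c:K\to\mathbb R^N_{\ge0}$ by
$$c(v)=E(v)+\kappa(v)_+\,e_1+q\,(-\kappa(v))_+\,e_d .$$
Then $c(v_1)=c^*$ and $c(v_d)=c^*/\lambda$.

### Step 3. The function $\Phi=\phi\circ c$ is convex on $K$

By homogeneity, it suffices to prove convexity on the segment from $v_1$ to $v_d$. On this segment $c$ is piecewise affine, so only its break points need checking.

Let $v$ be a break point, and let $u$ be a small positive multiple of $v_d-v_1$. We apply Lemma 3 to the three vectors $2c(v)$, $c(v-u)$ and $c(v+u)$. There are three cases.

*Case 1: $v$ lies on the ray of $v_t$, with $2\le t\le d-1$, and $\kappa(v)\ne0$.* The relation $v_{t-1}+v_{t+1}=gv_t$ gives
$$c(v-u)+c(v+u)=2c(v)+\varepsilon\gamma_t,\qquad\varepsilon>0 .$$
If $\kappa(v)<0$, then $t\le d-2$ by (5), and $c-E$ is supported in layer $d$ near $v$. If $\kappa(v)>0$, then $t\ge3$, and $c-E$ is supported in layer $1$ near $v$.

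In both situations $c-E$ vanishes in layers $t\pm1$ near $v$. So $c(v)$ vanishes in both of these layers, $c(v-u)$ vanishes in layer $t+1$, and $c(v+u)$ vanishes in layer $t-1$.

*Case 2: $\kappa(v)=0$, and $v$ lies on none of the rays of the $v_t$.* Then
$$c(v-u)+c(v+u)=2c(v)+\kappa(u)\,\beta,\qquad\kappa(u)>0 .$$
By (5), $E$ vanishes in layers $1$ and $d$ near $v$. So $c(v)$ vanishes in both of these layers, $c(v-u)$ vanishes in layer $1$, and $c(v+u)$ vanishes in layer $d$.

*Case 3: $\kappa(v)=0$, and $v$ lies on the ray of $v_t$.* Then $3\le t\le d-2$ by (5), and
$$c(v-u)+c(v+u)=2c(v)+\varepsilon\gamma_t+\kappa(u)\,\beta .$$
The rulings involved are independent, and the vanishing statements of both previous cases hold.

In every case Lemma 3 gives $2\Phi(v)\le\Phi(v-u)+\Phi(v+u)$. Thus $\Phi$ is convex.

Since $\Phi(v_1)=\phi(c^*)$ and $\Phi(v_d)=\phi(c^*)/\lambda$, convexity and (4) give
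$$\Phi(v_2)+q\,\Phi(v_{d-1})\le\nu\,\phi(c^*),\qquad \nu=a+\frac b\lambda+qb+\frac{qa}\lambda.\tag{6}$$

### Step 4. Closing the path

By (5),
$$c(v_2)=e_2+\Bigl(a\lambda-\frac{qb}\lambda\Bigr)e_d,\qquad q\,c(v_{d-1})=q\,e_{d-1}+\Bigl(\frac{qa}\lambda-b\lambda\Bigr)e_1 .$$
Put $\mu=g+qa/\lambda-b\lambda$, which is positive by (5). We claim that
$$c(v_2)+q\,c(v_{d-1})=\mu\,c^*+\eta .$$
The coefficients of $e_1$, $e_2$ and $e_{d-1}$ agree by inspection. The coefficients of $e_d$ agree exactly when
$$(g-a)(\lambda-q)=b\,(\lambda^2-q/\lambda),$$
and this follows from (3) and (4).

The vector $c^*$ vanishes in layers $2$ and $d-1$. The vector $c(v_2)$ vanishes in layer $d-1$, and $c(v_{d-1})$ vanishes in layer $2$. Lemma 3, applied to the rulings making up $\eta$, gives
$$\mu\,\phi(c^*)\le\Phi(v_2)+q\,\Phi(v_{d-1}).\tag{7}$$

By (6) and (7), $(\mu-\nu)\,\phi(c^*)\le0$. On the other hand, (3) and (4) give
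$$\mu-\nu=b\Bigl([d]-\lambda-q-\frac1\lambda\Bigr)=b\,\frac{q^2-1}{\lambda-q}>0 .$$
Hence $\phi(c^*)\le0$. The vector $c^*$ does not depend on $f$, so Lemma 4 proves Theorem A. ∎

## 5. Proofs of Theorem B and Corollary C

### Theorem B(1)

Let $Z$ be the compactification from §3.1. Shrink $Y$ so that $Y\setminus\{y\}$ is smooth. Choose a resolution $\widetilde Y\to Y$, an isomorphism away from $y$, on which the given map extends to a morphism $\psi:\widetilde Y\to Z$. We may assume that the fibre over $y$ is a curve. It is connected because $Y$ is normal.

Let $V$ be the real vector space spanned by the components of this fibre. Its intersection form is negative definite. For a line bundle $L$ on $Z$, let $[L]\in V$ be the element with the same degrees as $\psi^*L$ on these components. The divisor $\Delta_j=\psi^*D_j$ is supported on the fibre, so $\Delta_j=[\mathcal O(D_j)]$.

Identify $\Lambda=\operatorname{Pic}(\mathcal B)\otimes\mathbb R$ with the real span of the roots, so that $T_i$ corresponds to $\alpha_i$. Give $\Lambda$ an inner product invariant under $W$ and $\sigma$. Pullback along $B_j$ defines a linear map $z_j:\Lambda\to V$. Let $\|z_j\|$ be its Hilbert–Schmidt norm, where $V$ carries the negative of the intersection form.

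Fix $j\ge1$ and put $\alpha=\alpha_{i_j}$. The maps $z_j$ and $z_{j-1}$ agree on $\alpha^\perp$, because those classes come from $\mathcal P_{i_j}$. Moreover,
$$z_j(\alpha)+z_{j-1}(\alpha)=2\Delta_j,\qquad \bigl(z_j(\alpha)-z_{j-1}(\alpha)\bigr)\cdot\Delta_j=0.\tag{8}$$
For the first identity, work on $\mathcal B\times_{\mathcal P_{i_j}}\mathcal B$. The tensor product of the two pullbacks of $T_{i_j}$ is the line bundle of twice the diagonal. Indeed, both have degree $2$ on the fibres of the first projection, and they agree on the diagonal. The second identity holds because $B_{j-1}=B_j$ on the support of $\Delta_j$.

By (8), $z_j(\alpha)^2=z_{j-1}(\alpha)^2$. Hence $\|z_j\|=\|z_{j-1}\|$ for all $j$. But $z_N=z_0\circ F^*$, and $F^*$ is $q$ times an isometry. So $\|z_0\|=q\|z_0\|$, and every $z_j$ is zero.

By (8), every $\Delta_j$ is zero, so $\psi$ takes values in $X(w)$. Since $z_0=0$, an ample line bundle on $\mathcal B$ has degree zero on each exceptional curve. Thus $\psi$ is constant on the connected fibre over $y$. As $Y$ is normal, $\psi$ factors through $Y$. ∎

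### Theorem B(2)

One direction is clear. For the other, let $X$ be a connected component of $X(w)$, and suppose that $R=\mathcal O(X)$ is finitely generated. By [Ha], $X$ is an open subset of the normal variety $\operatorname{Spec}R$.

The complement $C$ of $X$ has codimension at least $2$. Otherwise, the approximation theorem for Krull domains would give a rational function whose only pole is a prime divisor in $C$. Such a function would be regular on $X$ without belonging to $R$.

Suppose that $C$ contains a closed point $y$. Cutting with $\dim X-2$ suitable hypersurfaces through $y$ gives an irreducible surface in which $y$ is an isolated point of the intersection with $C$. Apply part (1) to the normalization of this surface, near a point above $y$. The resulting map to $X$ agrees with the natural map to $\operatorname{Spec}R$, by separatedness. Hence $y\in X$, a contradiction. So $X=\operatorname{Spec}R$. ∎

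### Corollary C

Put $m=13q$, and choose $w'\in S_m$ with $X(w')$ not affine. Let $J\subset\{1,\dots,n\}$ have $m$ elements, and let $w''\in S_{n-m}$. Using the increasing bijections, let $w\in S_n$ act as $w'$ on $J$ and as $w''$ on the complement.

Taking direct sums of flags, interleaved according to $J$, gives an $F$-equivariant closed immersion of the product of two flag varieties into the flag variety of $\mathrm{GL}_n$. The preimage of $X(w)$ is $X(w')\times X(w'')$. Thus $X(w)$ contains a closed copy of $X(w')$ and is not affine.

If $w''$ has no cycle of length at most $m$, then $w$ determines $J$ and $w''$. By inclusion–exclusion, the proportion of such $w''$ tends to $e^{-(1+1/2+\dots+1/m)}$. The lower limit in the corollary is therefore at least $e^{-(1+1/2+\dots+1/m)}/m!$. ∎

## 6. The affineness claim in [BHL]

In [BHL], affineness is deduced from the assertion that the boundary of the Bott–Samelson compactification supports an ample divisor. This deduction requires the divisor to be effective. The same argument is used there to claim that the Lusztig cell
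$$\{B:(B,xB)\text{ has relative position }w\}$$
is affine for every regular semisimple $x\in G$. The following two observations do not use the pole estimates of §2.

**An effective ample boundary divisor need not exist.** In the setting of Theorem A, put $y_t=([d-t]+q\,[t-1])/[d-1]>0$. The table in §3.2 gives
$$\eta+\sum_{t=2}^{d-1}y_t\gamma_t=-\frac{([d]-q)\,e_1+(q\,[d]-1)\,e_d}{[d-1]}\le0 .$$
So there is a nonzero effective real $1$-cycle with nonpositive degree on every $D_j$. Consequently, no divisor $\sum m_jD_j$ with all $m_j\ge0$ is ample. Summing translates under $G^F$ shows that no effective divisor supported on the boundary is ample.

**A regular semisimple Lusztig cell can contain a projective line.** In $\mathrm{GL}_4$, take $x=\operatorname{diag}(a,a^{-1},b,b^{-1})$ with four distinct eigenvalues. Let $L$ be the plane spanned by $(1,1,0,0)$ and $(0,0,1,1)$. Then $L\cap xL=0$ and $(x+x^{-1})L\subset L$.

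For any line $\ell\subset L$, it follows that $x$ sends the flag
$$\ell\subset L\subset L+x\ell\qquad\text{to}\qquad x\ell\subset xL\subset xL+\ell .$$
These two flags have relative position $3412$ for every $\ell$. The corresponding Lusztig cell contains $\mathbb P(L)$, so it is not affine.

## References

- **[BHL]** P. Brosnan, J. Hong, D. Lee, *Geometry of regular semisimple Lusztig varieties*, arXiv:2504.15868, version of July 2026.
- **[Bo]** N. Bourbaki, *Groupes et algèbres de Lie*, Chapitres IV–VI.
- **[BR]** C. Bonnafé, R. Rouquier, *Affineness of Deligne–Lusztig varieties for minimal length elements*, J. Algebra 320 (2008), 1200–1206.
- **[DL]** P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976), 103–161.
- **[DMR]** F. Digne, J. Michel, R. Rouquier, *Cohomologie des variétés de Deligne–Lusztig*, Adv. Math. 209 (2007).
- **[GHK]** M. Gross, P. Hacking, S. Keel, *Mirror symmetry for log Calabi–Yau surfaces I*, Publ. Math. IHÉS 122 (2015).
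- **[GK]** E. Grosse-Klönne, *Integral structures in the $p$-adic holomorphic discrete series*, Represent. Theory 9 (2005).
- **[GS]** U. Görtz, S. Schröer, *Deligne–Lusztig varieties whose canonical divisors have negativity*, arXiv:2605.02522.
- **[Ha]** B. Haastert, *Die Quasiaffinität der Deligne–Lusztig-Varietäten*, J. Algebra 102 (1986).
- **[He]** X. He, *On the affineness of Deligne–Lusztig varieties*, J. Algebra 320 (2008), 1207–1219.
- **[Hs]** S. Harashita, *On the affineness of distinguished Deligne–Lusztig varieties*, J. Algebra (2013).
- **[Lu]** G. Lusztig, *Coxeter orbits and eigenspaces of Frobenius*, Invent. Math. 38 (1976).
- **[OR]** S. Orlik, M. Rapoport, *Deligne–Lusztig varieties and period domains over finite fields*, J. Algebra 320 (2008), 1220–1234.
- **[St]** R. Steinberg, *Finite reflection groups*, Trans. Amer. Math. Soc. 91 (1959).
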